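\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\textbf{The critical exponent for $C^{2,\delta}$ estimates of degenerate Monge-Amp\`ere equations in dimension three}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Daskalopoulos and Savin proved that convex solutions of
\[
\det\nabla^2u=|x|^\al
\]
in the plane are of class $C^{2,\delta}$ for every $\al>0$. We show that in dimension three an interior $C^{2,\delta}$ estimate holds if and only if
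\[
\al<\frac{8+4\sqrt{13}}{3}=7.474\ldots.
\]
The estimate extends to every smooth right hand side with a nondegenerate zero. In each higher dimension it holds for small $\al$ and fails for large $\al$. The proof reduces the estimate to a Liouville theorem for a linearized equation.
\end{abstract}

\section{Introduction}

A theorem of Daskalopoulos and Savin \cite{DS} states that, for every $\al>0$, convex solutions of
\be\label{eq:model}
\det\nabla^2u=|x|^\al
\ee
in dimension two are of class $C^{2,\delta}$ near the origin. The case $\al=2$ comes from the Weyl problem for a metric whose Gauss curvature has a nondegenerate zero, where Guan and Li \cite{GL} had obtained $C^{1,1}$ embeddings and asked for more. When the sections of a solution become eccentric, the blow-up limits solve $\det\nabla^2v=|x_1|^\al$. Jin and Xiong \cite{JX} classified the entire solutions of this equation in $\R^2$: up to a linear function and a linear change of variables, they equal $c|x_1|^{2+\al}+x_2^2/2$.

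These proofs use the partial Legendre transform, which linearizes the equation only in the plane. The behavior of solutions of \eqref{eq:model} near the origin in dimension $n\ge3$ is listed as an open problem in Mooney's survey \cite[Section 6.2]{M}. For degenerate equations in higher dimensions, $C^{1,1}$ estimates were obtained by Guan \cite{Guan} and Guan-Trudinger-Wang \cite{GTW}. Rios-Sawyer-Wheeden \cite{RSW} proved smoothness of solutions that are assumed to be $C^2$ with $n-1$ positive principal curvatures. Recently Mooney-Sen \cite{MS} and Jin-Mooney-Sen-Tu-Xiong \cite{JMSTX} treated the affine invariant equation $\det\nabla^2v=v^q$, whose solutions are asymptotically radial, in suitable coordinates, at an isolated zero.

In this paper we determine exactly when the $C^{2,\delta}$ estimate holds in dimension three. Let $F\in C^\infty(\R^n)$ be positive away from the origin, with $F(0)=0$ and $\nabla^2F(0)>0$. For $K>1$, let $\mathcal S_K$ be the set of convex generalized solutions of
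\be\label{eq:main}
\det\nabla^2u=F^{\al/2}\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\pa\Omega,
\ee
where $\Omega$ is any convex domain with $B_{1/K}\subset\Omega\subset B_K$. Put
\[
\al_*=\frac{8+4\sqrt{13}}3 .
\]
Our main result is the following.

\begin{thm}\label{thm:main}
Let $n=3$.

(i) If $0<\al<\al_*$, there is $\delta=\delta(\al)>0$ such that
\[
\|u\|_{C^{2,\delta}(\frac12\Omega)}\le C(\al,F,K)\quad\mbox{for all }K\mbox{ and all }u\in\mathcal S_K.
\]
In particular, strictly convex solutions of $\det\nabla^2u=F^{\al/2}$ are locally $C^{2,\delta}$.

(ii) If $\al\ge\al_*$ and $F=|x|^2$, no $\delta>0$ has this property. If $\al>\al_*$, then for some $K$ the Hessians of the members of $\mathcal S_K$ have no common modulus of continuity in any punctured neighborhood of the origin.
\end{thm}

The range in (i) contains $\al=2$, and so we obtain a result for the degenerate Minkowski problem.

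\begin{cor}\label{cor:mink}
Suppose that the surface area measure of a convex body in $\R^4$ has a smooth density on $\mathbb S^3$, all of whose zeros are nondegenerate. Then the support function of the body belongs to $C^{2,\delta}(\mathbb S^3)$.
\end{cor}

The same arguments give the following in higher dimensions.

\begin{thm}\label{thm:high}
Let $n\ge4$. There is $\al_n>0$ such that Theorem \ref{thm:main}(i) holds for $0<\al<\al_n$, with $\delta=\delta(n,\al)$. Theorem \ref{thm:main}(ii) holds without change. If $\al>\al^*:=(16+8\sqrt7)/3=12.38\ldots$, then \eqref{eq:model} has a strictly convex solution near the origin which is $C^{1,1}$ but not $C^2$.
\end{thm}

We do not settle the range $\al_n\le\al<\al_*$ for $n\ge4$. Nor do we know whether each individual solution in $\R^3$ is $C^2$ when $\al\ge\al_*$.

The number $\al_*$ arises as follows. Write $x=(z,y)\in\R^2\times\R$, let $(r,\theta)$ be polar coordinates for $z$, and set $\beta=2+\al/2$. One possible blow-up limit of \eqref{eq:model} is $cr^\beta+y^2/2$. The equation linearized at this limit has a solution $y\,r^\gamma\cos2\theta$ with $\gamma>0$. This solution grows under blow-up when $\gamma<\beta/2$, which means $\al>\al_*$. (The mode $\cos2\theta$ is also responsible for the instability of the radial solution found in \cite{DS}.) The main work is to show that nothing else can go wrong. We do this without classifying the entire solutions in $\R^3$: if the estimate fails, then at a suitably chosen scale the limit splits off a line.

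The paper is organized as follows. Section \ref{sec:plane} describes entire solutions in the plane, using the monotonicity formula of Collins-Tong \cite{CT} and a classification of Andrews \cite{An}. Section \ref{sec:linear} contains the Liouville theorem for the linearized equation. In Section \ref{sec:reg} we deduce the estimates by a blow-up argument of the type introduced by Simon \cite{Si}. The counterexamples are constructed in Section \ref{sec:counter}.

\section{Entire solutions in the plane}\label{sec:plane}

We first recall some facts valid in all dimensions. Let
\[
S_h=S_h(x_0)=\{u<\ell+h\},\qquad L_u=u^{ij}\pa_{ij},
\]
where $\ell$ is the supporting plane of $u$ at $x_0$ and $(u^{ij})=(\nabla^2u)^{-1}$. For entire solutions we take $x_0=0$ and $\ell=0$.

The letter $q$ denotes a nonnegative polynomial of degree at most two, not identically zero. We call $f$ \emph{admissible} if $\frac12q^{\al/2}\le f\le2q^{\al/2}$ for some $q$. This class is affine invariant. By the Remez inequality, for every bounded convex set $S$,
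\be\label{eq:remez}
|\{x\in S:q(x)\le t^2\sup\nolimits_Sq\}|\le C(n)\,t\,|S|.
\ee
Thus $f\,dx$ is doubling and satisfies the condition $\mu_\infty$ of \cite{CG}, with constants depending only on $n$ and an upper bound for $\al$. The following facts then hold for solutions of $\det\nabla^2u=f$.

\medskip

(a) (Caffarelli \cite{C1}; see also \cite{G}.) If the set where $u$ agrees with a supporting plane is not a point, it has no extreme point in the domain. Hence entire solutions, and solutions with zero boundary values, are strictly convex. A compactly contained section is comparable to an ellipsoid $x_0+T(B_1)$, and
\be\label{eq:vol}
|S_h|\int_{S_h}f\simeq h^n .
\ee
We call $h^{-1}(u-\ell)(x_0+Tx)$ the \emph{normalization} of $u$ at height $h$. Normalized solutions satisfy uniform interior strict convexity and H\"older gradient estimates. If their sections $S_R$ are compactly contained in the domains for larger and larger $R$, a subsequence converges in $C^1_{loc}$ to an entire solution. The convergence is smooth wherever the densities converge smoothly to a positive limit.

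\medskip

(b) (Caffarelli-Guti\'errez \cite{CG}.) If $u$ is smooth, nonnegative solutions of $L_u\varphi=0$ in $S_{2h}$ satisfy $\sup_{S_h}\varphi\le C\inf_{S_h}\varphi$. Consequently, bounded solutions satisfy uniform interior H\"older estimates in normalized sections.

\medskip

Now let $\beta=2+\al/2$, and consider entire solutions of
\be\label{eq:plane}
\det\nabla^2v=|z|^\al\quad\mbox{in }\R^2,\qquad v(0)=0,\quad\nabla v(0)=0.
\ee
The next lemma is a version, with a smooth weight, of the monotonicity formula in \cite{CT}.

\begin{lem}\label{lem:mono}
Let $w=z\cdot\nabla v$, $\kappa=(2+\al)/\beta$, and
\[
I(h)=h^{-\kappa}\int_{\R^2}e^{-w/h}|z|^\al\,dz.
\]
Then $I$ is nonincreasing, and it is constant only if $v$ is homogeneous of degree $\beta$. As $h\to\infty$, the functions $h^{-1}v(h^{1/\beta}z)$ converge along subsequences to homogeneous solutions. The same holds as $h\to0$ if $(\operatorname{diam}S_h)^2/|S_h|$ stays bounded.
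\end{lem}

\begin{proof}
Let $p=\nabla v$, and let $\langle\cdot\rangle$ be the average with respect to $e^{-w/h}|z|^\al dz=e^{-w/h}dp$. Integrating by parts along rays, first in $z$ and then in $p$, we get
\[
\langle w+v_{ij}z_iz_j\rangle=(2+\al)h,\qquad\langle w+v^{ij}p_ip_j\rangle=2h.
\]
Hence $X=(\nabla^2v)z-(\beta-1)p$ satisfies
\[
\langle v^{ij}X_iX_j\rangle=\beta^2(\kappa h-\langle w\rangle)=-\beta^2h^2I'/I.
\]
This proves the monotonicity. If $I$ is constant, then $X=0$, so $\nabla v$ is homogeneous of degree $\beta-1$.

Let $d=\operatorname{diam}S_h$. By (a) we have $v\le w\le Cv$ and $|S_h|^2d^\al\simeq h^2$. Therefore
\[
I(h)\simeq h^{-\kappa}|S_h|d^\al\simeq(d^2/|S_h|)^{\al/(2\beta)}.
\]
So $I$ is bounded below by a positive constant, and the sections have bounded eccentricity as $h\to\infty$. In both cases of the lemma the rescalings are compact and $I$ has a finite limit. By dominated convergence, $I$ is constant for every limit function.
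\end{proof}

Write a homogeneous solution as $v=H^\beta$ with $H=rg(\theta)$. Then \eqref{eq:plane} becomes
\be\label{eq:ode}
g''+g=\beta^{-2}(\beta-1)^{-1}g^{-3-\al}.
\ee
This is the equation of homothetic solutions of the flow by the power $1/(3+\al)$ of curvature. We use the following result of Andrews \cite{An}.

\medskip

(c) The period of the nonconstant positive solutions of \eqref{eq:ode} increases with their amplitude, from $2\pi/\sqrt{4+\al}$ to $\pi$. Up to rotation, the homogeneous solutions of \eqref{eq:plane} are the radial one and, for each integer $3\le k<\sqrt{4+\al}$, one solution for which $g$ has minimal period $2\pi/k$.

\section{A Liouville theorem for the linearized equation}\label{sec:linear}

For a homogeneous solution $v=H^\beta$, the metric $\nabla^2v$ equals
\[
\beta v\Big((\beta-1)\frac{dH^2}{H^2}+\frac{g''+g}{g}\,d\theta^2\Big),
\]
and $L_v$ is its weighted Laplacian for the measure $|z|^\al dz$. Consequently, for $\zeta=\zeta(\theta)$,
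\be\label{eq:sep}
L_v(H^\gamma\zeta)=\frac{H^{\gamma-\beta}}{\beta}\big(P(\gamma)\zeta+\A\zeta\big),\quad
P(\gamma)=\frac{\gamma(\gamma+\beta-2)}{\beta-1},\quad
\A\zeta=\frac{(g^2\zeta')'}{g(g''+g)}.
\ee
Note that $P(1)=1$ and $P(\beta)=4+\al$. The constants in our theorems are determined by
\be\label{eq:crit}
P(\beta/2)<4\iff\al<\al_*,\qquad P(\beta/2-1)>4\iff\al>\al^*.
\ee
The functions $\cos\theta/g$ and $\sin\theta/g$ correspond to linear functions of $z$ and have two zeros each. So the three lowest eigenvalues of $-\A$ on the circle are $0,1,1$.

\begin{lem}\label{lem:gap}
If $0<\al<12$, all other eigenvalues of $-\A$ are at least $4$.
\end{lem}

\begin{proof}
In the radial case $\A=\pa_\theta^2$. By (c), the only other case is that $\al>5$ and $g$ has minimal period $2\pi/3$. We may assume that $g$ is maximal at $0$, so that $g$ is even and decreasing on $(0,\pi/3)$.

\emph{Step 1}: The lowest nonzero $2\pi/3$-periodic eigenvalue is $4+\al$.

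This eigenvalue is the smaller of the first Dirichlet eigenvalue and the first nonzero Neumann eigenvalue on $(0,\pi/3)$. Since $L_vv_\theta=0$, the Dirichlet eigenvalue is $4+\al$, with eigenfunction $g'/g$.

Embed $g$ in the family of even solutions of \eqref{eq:ode} with maximum $g(0)=a$ and half period $T(a)$. Then $\zeta=\pa_ag/g$ solves $-\A\zeta=(4+\al)\zeta$, with $\zeta(0)>0$ and $\zeta'(0)=0$. By Sturm separation it has exactly one zero in $(0,\pi/3)$, and $\zeta(\pi/3)<0$. Differentiating $g'(T(a))=0$ and using (c), we find
\[
\zeta'(\pi/3)=-T'(a)\,(g''/g)(\pi/3)\le0.
\]
By Sturm comparison, the first nonzero Neumann eigenvalue is at least $4+\al$.

\emph{Step 2}: Comparison within a spectral band.

We apply Floquet theory \cite{Ea} to $\A$, whose coefficients have period $2\pi/3$. The second band is parametrized by the rotation number $k\in(3/2,3)$. For such $k$, the equation $-\A\zeta=\Lambda(k)\zeta$ has a solution $\zeta=Ae^{i\phi}$, where $A>0$ and $\phi'$ are periodic, $\phi'$ has mean $k$, and $J=g^2A^2\phi'$ is constant. The eigenvalue that we have to estimate is $\Lambda(2)$, and $\Lambda(3^-)=4+\al$ by Step 1.

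Normalize $A$ so that $g(g''+g)A^2$ has mean one. The first variation formula for eigenvalues gives $\Lambda'(k)=2J$. Also, $\Lambda(k)$ is the mean of $g^2(A'^2+A^2\phi'^2)$, and so $\Lambda(k)\ge Jk$. Thus $\Lambda(k)/k^2$ is nonincreasing. (This is an analogue of the inequality of Moser and Deift-Simon \cite{DeS} for Schr\"odinger operators.) We conclude that $\Lambda(2)\ge\frac49(4+\al)>4$.
\end{proof}

\begin{defn}
Let $u$ be an entire solution of $\det\nabla^2u=q^{\al/2}$. A function $\varphi$ is \emph{$u$-harmonic} if, on every ball, $(u,\varphi)$ is a uniform limit of smooth pairs $(u_j,\varphi_j)$ such that $u_j$ is convex, $\det\nabla^2u_j$ is positive and admissible, and $L_{u_j}\varphi_j=0$.
\end{defn}

This notion is preserved by affine changes of variables, by adding affine functions, and by locally uniform limits. Such functions satisfy the H\"older estimates in (b). The cofactor matrices of $\nabla^2u_j$ are divergence free and converge weakly as measures, so
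\be\label{eq:weak}
\int\varphi\,(\operatorname{cof}\nabla^2u)^{ij}\psi_{ij}=0\quad\mbox{for all }\psi\in C_c^\infty.
\ee
We measure the distance from affine functions by
\[
\E(\varphi,S)=\inf_{\ell\ \rm affine}\ \sup_S|\varphi-\ell|.
\]

\begin{prop}\label{prop:model}
Let $u=v(z)+|y|^2/2$, where either $z\in\R$ and $v=c|z|^{2+\al}$, or $z\in\R^2$ and $v$ is a homogeneous solution of \eqref{eq:plane}. Let $\frac12<s<\frac12+\frac1{2+\al}$. If $\varphi$ is $u$-harmonic and $\E(\varphi,S_R)\le CR^s$ for $R\ge1$, then
\[
\varphi=\varphi_0(z)+a\cdot y\quad\mbox{for a constant vector }a.
\]
In the first case $\varphi_0$ is affine. In the second case it is affine provided that $\al<12$ and $P(s\beta)<4$.
\end{prop}

\begin{proof}
We have $S_{\lambda R}\subset\lambda^{1/2}S_R$ for $\lambda\ge1$. Summing the differences of the best affine approximations on dyadic sections, we obtain $|\varphi|\le C(1+u)^s$.

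Mollify $\varphi$ in $y$. All $y$-derivatives of the resulting function have the same growth and satisfy \eqref{eq:weak}. Let $d\mu=|z|^\al dzdy$. Since $u^{ij}u_iu_j\le Cu$, each of these functions, say $\psi$, satisfies the Caccioppoli inequality
\be\label{eq:cacc}
\int_{S_R}|\nabla_y\psi|^2d\mu\le\frac CR\int_{S_{2R}}\psi^2d\mu .
\ee
The integration by parts is justified as follows. In the first case, $\psi_{zz}=-v''\Delta_y\psi$ shows that $\psi\in C^2$. In the second case, $\psi$ is smooth for $z\ne0$, and a cutoff of the form $\chi(v/\va)$ contributes $O(\va^{\kappa-1})$, where $\kappa>1$.

Iterating \eqref{eq:cacc} and letting $R\to\infty$, we see that the mollified function is a polynomial in $y$. Its degree is at most $2s<2$. Hence $\varphi=\varphi_0(z)+y\cdot\varphi_1(z)$, where $\varphi_0$ and $\varphi_1$ solve the linearized equation of $v$, and
\[
|\varphi_0|\le C(1+v)^s,\qquad|\varphi_1|\le C(1+v)^{s-1/2}=o(|z|)\quad\mbox{as }|z|\to\infty.
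\]
In the first case both functions are affine, so $\varphi_1$ is constant. In the second case we expand them in eigenfunctions of $\A$. For an eigenvalue $\Lambda$, the equation $P(\gamma)=\Lambda$ has one negative root, which is excluded by boundedness at the origin, and one nonnegative root. The growth bounds show that $\varphi_1$ is constant and that only eigenvalues $\Lambda\le P(s\beta)$ occur in $\varphi_0$. Lemma \ref{lem:gap} completes the proof.
\end{proof}

\begin{thm}\label{thm:liou}
For each $n\ge3$ there is $\al_n>0$, with $\al_3=\al_*$, such that the following holds for $0<\al<\al_n$. Let $u=v(z)+y^2/2$, $(z,y)\in\R^{n-1}\times\R$, be an entire solution of $\det\nabla^2u=q(z)^{\al/2}$. If $\varphi$ is $u$-harmonic and $\E(\varphi,S_R)\le CR^{1/2}$ for $R\ge1$, then $\varphi$ is affine.
\end{thm}

\begin{proof}
Call $(u,\varphi)$ \emph{bad of order $s$} if $\varphi$ is $u$-harmonic, not affine, and $\E(\varphi,S_R)\le CR^s$ for $R\ge1$. Given such a pair and $s'>s$, choose $R_j\ge j$ maximizing $R^{-s'}\E(\varphi,S_R)$ on $[j,\infty)$. Normalize $u$ at height $R_j$, preserving its split form. Subtract from $\varphi$ its best affine approximation on $S_{R_j}$, and divide by $\E(\varphi,S_{R_j})$. By (a) and (b), a subsequence converges to a pair $(u',\varphi')$ with
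\be\label{eq:down}
\E(\varphi',S_1)=1,\qquad\E(\varphi',S_R)\le R^{s'}\quad\mbox{for }R\ge1.
\ee
Thus some blow-down of $u$ belongs to a bad pair of order $s'$.

\medskip

Case 1: $n=3$ and $\al<\al_*$.

By \eqref{eq:crit}, we can fix $s>1/2$ in the range of Proposition \ref{prop:model} with $P(s\beta)<4$. Suppose that there is a bad pair of order $1/2$. After one blow-down, we have a bad pair of order less than $s$ for which $q$ is a constant or a quadratic form.

If $q$ is constant, then $v$ is quadratic by J\"orgens' theorem. So $\varphi$ is a harmonic function of subquadratic growth in suitable coordinates, and it is affine. If $q$ has rank one, the theorem of Jin and Xiong \cite{JX} puts $u$ in the first form of Proposition \ref{prop:model}, after a linear change of variables. If $q$ has rank two, we may assume $q=|z|^2$. By Lemma \ref{lem:mono}, a second blow-down gives a bad pair of order $s$ with $v$ homogeneous. Each alternative is a contradiction.

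\medskip

Case 2: $n\ge4$.

Suppose that there are bad pairs of order $1/2$ for a sequence of exponents tending to $0$. We may assume that they are normalized and satisfy \eqref{eq:down} with $s'=3/4$. The constants in (a) and (b) are uniform, so a subsequence converges. By \eqref{eq:remez}, the limit $u$ has constant Monge-Amp\`ere density. It is quadratic by the J\"orgens-Calabi-Pogorelov theorem for generalized solutions (see \cite{CL}). By \eqref{eq:weak} and the growth bound, the limit $\varphi$ is affine. This contradicts $\E(\varphi,S_1)=1$.
\end{proof}

\section{Estimates below the critical exponent}\label{sec:reg}

Let $n\ge3$. After a linear change of variables, $F=|x|^2+O(|x|^3)$. By the stability of generalized solutions, it suffices to prove estimates independent of $\va\in(0,1)$ for the smooth solutions of
\[
\det\nabla^2u=\rho^\al\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\pa\Omega,\qquad\rho=(F+\va^2)^{1/2}.
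\]
Here $\rho^2\simeq|x|^2+\va^2$ and $|\nabla\rho|\le C$. The solutions are uniformly strictly convex, and the classical interior estimates hold away from the origin.

Fix a small $r_0$ such that in $B_{r_0}$ the density is admissible and $\Delta\log\rho^2\ge\rho^{-2}$. This is possible because $2n-4>1$. Differentiating the equation gives
\be\label{eq:sub}
|L_uu_i|\le C\rho^{-1},\qquad L_u\Delta u\ge\Delta\log\rho^\al\ge\tfrac\al2\rho^{-2}\quad\mbox{in }B_{r_0}.
\ee
By the maximum principle, $\Delta u\le M$ in $B_{r_0}$ for a constant $M=M(n,\al,F,K)$. Thus solutions of \eqref{eq:main} are locally $C^{1,1}$ for every $\al>0$.

We consider sections with center $x_0\in B_{r_0/2}$ and height $h\le h_0$, where $h_0<1$ is so small that they lie in $B_{r_0}$. Put $d=\sup_{S_h}\rho$. Since $S_h\subset B_{Cd}$, it follows from \eqref{eq:vol} that
\be\label{eq:d}
d\ge ch^{\frac12-\sigma_1},\qquad\sigma_1=\frac{\al}{4n+2\al}.
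\ee

\begin{lem}\label{lem:repl}
Let $L_u\varphi=0$ in $S_h$ and $\varphi=u_i$ on $\pa S_h$. Then
\[
|u_i-\varphi|\le Ch^{\frac12+\sigma_2}\quad\mbox{in }S_h,\qquad\sigma_2=\frac{\sigma_1}{4n}.
\]
\end{lem}

\begin{proof}
Let $\varrho=h^{1/2+\sigma_2}$ and $w=\pm(u_i-\varphi)+C_1\varrho(\Delta u-M)$. Then $w\le0$ on $\pa S_h$. For large $C_1$, \eqref{eq:sub} gives $L_uw\ge0$ where $\rho\le\varrho$, and $L_uw\ge-C/\rho$ elsewhere.

By \eqref{eq:remez}, the set $\{\rho\le td\}$ carries at most a fraction $Ct$ of the Monge-Amp\`ere measure of $S_h$. The Alexandrov-Bakelman-Pucci inequality and \eqref{eq:vol} give
\[
\sup w\le C|S_h|^{1/n}\Big(\int_{S_h\cap\{\rho>\varrho\}}\rho^{-n}\rho^\al\Big)^{1/n}\le Ch\Big(\frac{t^{1/n}}{\varrho}+\frac1{td}\Big).
\]
Take $t=h^{\sigma_1/2}$ and use \eqref{eq:d}.
\end{proof}

\begin{proof}[Proof of the estimates in Theorems \ref{thm:main} and \ref{thm:high}]
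Let $\al<\al_n$. Define
\[
E(h)=h^{-1/2}\max_i\E(u_i,S_h),\qquad\lambda(h)=\sup_{S_h}\Delta u\le M.
\]
The function $u-\ell$ is nonnegative and its Hessian is at most $\lambda(h)$ in $S_h$. Hence $|\nabla(u-\ell)|^2\le2\lambda(h)h$ in $S_h$, and so $E(h)^2\le2\lambda(h)$.

\medskip

Claim: There is $t=t(n,\al)>0$ such that, for every $F$ and $K$, the quantity
\[
N(h)=\lambda(h)\,E(h)^t\,h^{-t^2}
\]
is bounded independently of $u$, $\va$, $x_0$ and $h$.

\medskip

The claim gives $E(h)\le Ch^{t^2/(2+t)}$. Since $S_h(x_0)$ contains the ball of radius $c\sqrt h$ about $x_0$, Campanato's criterion applied to $\nabla u$ then gives the $C^{2,\delta}$ estimate. We prove the claim by contradiction.

\medskip

\emph{Step 1}: Choice of scales.

For each $j$, let $t=1/j$ and take $F$, $K$ for which $N$ is unbounded. We can choose a solution, a center $x_j$ and a height $h_j$ such that $N(h_j)$ is as large as we wish and $N(h)\le N(h_j)$ for $h_j\le h\le h_0$. Since $N(h)\le Ch^{-t^2}$, the height $h_j$ is then as small as we wish. We make it so small that the finitely many constants used below which depend on the $j$-th choice of $F$ and $K$ are at most $|\log h_j|$. As $E$ and $\lambda$ are bounded, we may also assume
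\be\label{eq:lower}
E(h_j)\ge h_j^t,\qquad\lambda(h_j)\ge h_j^{t^2}.
\ee
For $1\le R\le h_0/h_j$ we have $\lambda(Rh_j)\ge\lambda(h_j)$ and $E(Rh_j)\ge R^{-1/2}E(h_j)$. Therefore $N(Rh_j)\le N(h_j)$ implies
\be\label{eq:growth}
E(Rh_j)\le R^tE(h_j),\qquad\lambda(Rh_j)\le R^{t^2+t/2}\lambda(h_j).
\ee

Let $\tilde u_j$ be the normalization at height $h_j$, with matrix $T_j$, and let $d_j=\sup_{S_{h_j}}\rho$. We have $\|T_j\|\to0$ and $\|T_j\|\le Cd_j$. So along a subsequence $d_j^{-2}\rho^2(x_j+T_jx)$ converges smoothly to a polynomial $q$, and $\tilde u_j$ converges to an entire solution $\tilde u$ with density $cq^{\al/2}$. The convergence is smooth off $Z=\{q=0\}$.

Choose $i$ realizing $E(h_j)$. Subtract from $u_i$ its best affine approximation on $S_{h_j}$, divide by $h_j^{1/2}E(h_j)$, and pass to the normalized variables. By Lemma \ref{lem:repl} and \eqref{eq:lower}, on each $S_R$ these functions differ by $o(1)$ from solutions of $L_{\tilde u_j}\varphi=0$. By (b) and \eqref{eq:growth}, a subsequence converges to a $\tilde u$-harmonic function $\varphi$ with
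\be\label{eq:bad}
\E(\varphi,S_1)=1,\qquad\E(\varphi,S_R)\le R^{1/2}\quad\mbox{for }R\ge1.
\ee

\emph{Step 2}: The rescaled Laplacians converge to a constant.

In the normalized variables, $\Delta u/\lambda(h_j)$ becomes
\[
G_j=\operatorname{tr}(B_j\nabla^2\tilde u_j),\qquad B_j=\frac{h_j}{\lambda(h_j)}(T_j^\top T_j)^{-1}.
\]
We know that $L_{\tilde u_j}G_j\ge0$ and $\sup_{S_1}G_j=1$. By \eqref{eq:growth}, $\sup_{S_R}G_j\to1$ for each $R\ge1$. Evaluating $G_j$ at a point off $Z$ shows that $B_j$ is bounded, so we may assume $B_j\to B\ge0$. We assert that
\be\label{eq:trace}
\operatorname{tr}(B\nabla^2\tilde u)=1\quad\mbox{off }Z.
\ee
If not, there are a closed ball $Q$ disjoint from $Z$, a large $R$ and $\eta>0$ such that the nonnegative supersolutions $w_j=\sup_{S_R}G_j-G_j$ are at least $\eta$ on $Q$. Then $w_j\ge\eta\psi_j$ in $S_R\setminus Q$, where
\[
L_{\tilde u_j}\psi_j=0,\qquad\psi_j=1\ \mbox{ on }\pa Q,\qquad\psi_j=0\ \mbox{ on }\pa S_R.
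\]
The operators are uniformly elliptic near $Q$, so $\psi_j\ge1/2$ in a fixed neighborhood of $\pa Q$. A Harnack chain gives $\psi_j\ge c$ on $S_1\setminus Q$. This contradicts $\inf_{S_1}w_j\to0$.

\medskip

\emph{Step 3}: The limit splits off a line.

By \eqref{eq:trace}, $B\neq0$. Let $e_j\to e$ be unit eigenvectors of $B_j$ whose eigenvalues have a positive limit. By \eqref{eq:lower} and \eqref{eq:d},
\[
|T_je_j|^2\le C\frac{h_j}{\lambda(h_j)}\le Ch_j^{1-t^2},\qquad\mbox{and hence}\quad\frac{|T_je_j|}{d_j}\to0.
\]
Since $|\nabla\rho|\le C$, the polynomial $q$ is constant in the direction $e$. So $q$ is constant along the range of $B$.

Write $B=\sum b_e\,e\otimes e$ with $b_e>0$. Differentiating the equation twice and using \eqref{eq:trace}, we get
\[
0=L_{\tilde u}\operatorname{tr}(B\nabla^2\tilde u)=\sum b_e\,\tilde u^{ik}\tilde u^{lm}\tilde u_{ile}\tilde u_{kme}\quad\mbox{off }Z.
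\]
Thus $\tilde u_e$ is affine on each component of $\R^n\setminus Z$. The set $Z$ is empty or an affine subspace parallel to $e$. If it is a hyperplane, then on each side $\nabla\tilde u(x+e)-\nabla\tilde u(x)$ equals the constant $\nabla\tilde u_e$. The two constants agree because $\tilde u\in C^1$.

So $\tilde u_e$ is linear in $\R^n$, and $\tilde u_{ee}>0$ by strict convexity. Take $y=\tilde u_e/\sqrt{\tilde u_{ee}}$, and let $z$ be linear coordinates that are constant along $e$. Then $\tilde u=v(z)+y^2/2$ and $q=q(z)$. Now \eqref{eq:bad} contradicts Theorem \ref{thm:liou}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mink}]
Let $f$ be the density. Extend the support function with homogeneity one and restrict it to a tangent hyperplane of $\mathbb S^3$. The restriction is an entire solution of $\det\nabla^2u=(1+|x|^2)^{-5/2}f$, where $f$ is read in the projective chart. The right hand side is locally admissible, so $u$ is strictly convex by (a). Apply Theorem \ref{thm:main} with $\al=2$ in a small section about each zero of $f$.
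\end{proof}

\section{Counterexamples}\label{sec:counter}

In this section $n\ge3$, $\al\ge\al_*$ and $x=(z,y)\in\R^2\times\R^{n-2}$. A function of $z$ is called \emph{symmetric} if it is even in $z_1$ and in $z_2$, and invariant under their exchange.

We define a symmetric homogeneous solution $V=H^\beta$ of \eqref{eq:plane}. For $\al\le12$ it is the radial solution. For $\al>12$ it is the solution in (c) with $k=4$, rotated so that $g'>0$ on $(0,\pi/4)$.

Our barriers rely on the following observation. Let $a_0$ be a positive definite matrix, used to measure norms. Suppose that $\Phi>0$ and that, for some $m>0$,
\be\label{eq:obs}
a_0^{ij}\Phi_{ij}\ge cm,\qquad|\nabla^2\Phi|\le C\big(m+|\nabla\Phi|^2/\Phi\big).
\ee
Then for every $\nu>0$ there is $\eta=\eta(n,c,C,\nu)>0$ such that
\[
a^{ij}(\Phi^{1+\nu})_{ij}=(1+\nu)\Phi^\nu\big(a^{ij}\Phi_{ij}+\nu a^{ij}\Phi_i\Phi_j/\Phi\big)\ge0
\]
whenever $(1-\eta)a_0\le a\le(1+\eta)a_0$.

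\begin{lem}\label{lem:V}
(i) The first Dirichlet eigenvalue $\Lambda$ of $-\A$ on $(-\pi/4,\pi/4)$, for the solution $V$, is at most $4$.

(ii) There is $\eta_0>0$ with the following property. If $v$ is a symmetric solution of \eqref{eq:plane} and $|v-V|\le\eta_0R$ on $\{V<R\}$ for all $R\ge1$, then $v=V$.
\end{lem}

\begin{proof}
(i) We have $z_1V_1-z_2V_2=\beta V\zeta$, where $\zeta=\cos2\theta-(g'/g)\sin2\theta$. On the interval, $\zeta\le\cos2\theta$; moreover $\zeta(0)=1$ and $\zeta(\pm\pi/4)=0$. Since $L_V(z_1V_1-z_2V_2)=\al\cos2\theta$, \eqref{eq:sep} gives
\[
-\A\zeta=(4+\al)\zeta-\al\cos2\theta\le4\zeta.
\]
Use the positive part of $\zeta$ as a test function.

(ii) By symmetry the sections of $v$ are comparable to disks. By Lemma \ref{lem:mono}, all blow-ups and blow-downs of $v$ are symmetric homogeneous solutions. There are finitely many of these by (c), so for small $\eta_0$ every blow-down is $V$. If some blow-up is $V$, then $I$ is constant and $v=V$. This finishes the case $\al\le12$, where $V$ is the only symmetric homogeneous solution.

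Let $\al>12$. The function $v_\theta$ solves $L_vv_\theta=0$ in the sector $0<\theta<\pi/4$ and vanishes on its sides. It is positive on large arcs, since $g'>0$ inside the interval and $g''\ne0$ at the endpoints. Hence $v_\theta>0$ in the sector. By (c), each blow-up is then $V$ or radial.

Suppose that all blow-ups are radial. Since $P(\beta)>16$, we can choose $\gamma,\nu>0$ with $P(\gamma)>16$ and $(1+\nu)\gamma<\beta$. The function $\Phi=r^\gamma\sin4\theta$ satisfies \eqref{eq:obs} for the radial operator, with $m=r^{-\beta}\Phi$. So $L_v\Phi^{1+\nu}\ge0$ in the sector near the origin. The Hopf lemma on an arc and the maximum principle give $v_\theta\ge c\Phi^{1+\nu}$ there. This contradicts $|v_\theta|\le Cr^\beta$.
\end{proof}

Set
\[
U=V(z)+\tfrac12|y|^2,\qquad\Sigma_h=\{U<h\},\qquad f_\tau=(|z|^2+\tau^2|y|^2)^{\al/2}.
\]
For $\tau>0$, the equation $\det\nabla^2u=f_\tau$ is equivalent to \eqref{eq:model} by a dilation in $y$ and multiplication by a constant. If $u$ solves it, then
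\[
u_h=h^{-1}u(h^{1/\beta}z,h^{1/2}y)
\]
solves the same equation with $\tau$ replaced by $\tau h^{\sigma_0}$, where $\sigma_0=\frac12-\frac1\beta>0$.

We use two types of boundary data, the second only for $n\ge4$:
\[
\begin{array}{lll}
\mbox{type I:}&b=y_1(z_1^2-z_2^2),&\mathcal C=\{|z_2|<z_1,\ y_1>0\};\\[2pt]
\mbox{type II:}&b=y_1y_2(z_1^2-z_2^2),&\mathcal C=\{|z_2|<z_1,\ y_1>0,\ y_2>0\}.
\end{array}
\]
Fix a ball $B\supset\overline{\Sigma_3}$ centered at $0$. For $\va\ge0$ and $\tau>0$, solve
\[
\det\nabla^2u=f_\tau\quad\mbox{in }B,\qquad u=U+\va b\quad\mbox{on }\pa B.
\]
Subtract $u(0)$ and call the result $u^{\va,\tau}$. It converges uniformly to $U$ as $\va,\tau\to0$.

This solution is strictly convex, by the argument of \cite{C2}. Otherwise, by (a), it agrees with a supporting plane on a chord of $B$. The boundary data are $C^{1,1}$, so $u$ separates at most quadratically from that plane near the chord. This is impossible at an interior point of the chord where $f_\tau>0$, since sections of height $h$ there have volume $O(h^{n/2})$. It follows that $u^{\va,\tau}$ is real analytic away from the origin.

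By uniqueness, $u=u^{\va,\tau}$ is invariant under all sign changes of coordinates and exchanges of $z_1,z_2$ that preserve $b$. In particular, $\nabla u(0)=0$. Also, $u(z,-y)=u(z,y)$ for type II and for $\va=0$. Let $\bar x$ be obtained from $x$ by exchanging $z_1$ and $z_2$, and put
\[
D(x)=u(x)-u(\bar x).
\]
Then $D$ is odd across each wall of $\mathcal C$. For $\va>0$, the comparison principle and the strong maximum principle give $D>0$ in $\mathcal C\cap B$.

\begin{lem}\label{lem:even}
Let $u=u^{\va,\tau}$ satisfy $u(z,-y)=u(z,y)$, and let $\omega(h)=\sup_{\Sigma_1}|u_h-U|$. For every $\eta>0$, if $\va$ and $\tau$ are small enough, then $\omega(h)\le\eta$ for all $0<h\le1$.
\end{lem}

\begin{proof}
Let $e(h)=\max_i\E(\pa_{y_i}u_h,\Sigma_1)$. These derivatives are odd in $y$, so their best affine approximations can be taken to be linear functions of $y$.

\emph{Step 1}: There are $\eta_1,\sigma,c_0,C>0$ such that, if $\tau\le1$ and $\omega\le\eta_1$ on $[h_1,1]$, then
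\be\label{eq:decay}
e(h)\le C(e(1)+\tau^{c_0})h^\sigma\quad\mbox{on }[h_1,1].
\ee

Fix $R$, and suppose that $h$ and $\eta_1$ are small. Let $\hat u$ solve
\[
\det\nabla^2\hat u=(|z|^2+\tau^2h^{2\sigma_0})^{\al/2}\quad\mbox{in }\{u_h<4R\},
\]
with the same boundary values as $u_h$. The two densities differ by at most $C_R\tau h^{\sigma_0}$. The Alexandrov estimate and interpolation with the H\"older gradient estimates give
\be\label{eq:hat}
|\nabla u_h-\nabla\hat u|\le C_R(\tau h^{\sigma_0})^{c_0}\quad\mbox{in }\Sigma_R,
\ee
where $c_0=c_0(n,\al)$. Note that $L_{\hat u}\pa_{y_i}\hat u=0$. Fix $0<\sigma<\min\{c_0\sigma_0,1/(2+\al)\}$.

Suppose that \eqref{eq:decay} fails along a sequence with $\eta_1\to0$ and $C\to\infty$. Let $h_j$ maximize $h^{-\sigma}e(h)$ on $[h_1,1]$. Since $e(h)\le h^{-1/2}e(1)$, we have $h_j\to0$, and then $u_{h_j}\to U$ locally uniformly. The error in \eqref{eq:hat} is $o(e(h_j))$. Subtract from a suitable $\pa_{y_i}u_{h_j}$ its best approximation and divide by $e(h_j)$. In the limit we get a $U$-harmonic function $\varphi$, odd in $y$, with
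\[
\E(\varphi,\Sigma_1)=1,\qquad\E(\varphi,\Sigma_R)\le R^{1/2+\sigma}\quad\mbox{for }R\ge1.
\]
By Proposition \ref{prop:model} and oddness, $\varphi=a\cdot y$. This is a contradiction.

\emph{Step 2}: Conclusion.

We may assume $\eta\le\min\{\eta_0,\eta_1\}$. Suppose that the lemma fails along a sequence $\va,\tau\to0$, and let $h_j$ be the largest height with $\omega(h_j)=\eta$. Then $h_j\to0$ and $e(1)\to0$. Summing \eqref{eq:decay} over dyadic heights, we find that $\nabla_yu_{h_j}\to y$ locally uniformly. So a subsequence of $u_{h_j}$ converges to $v(z)+|y|^2/2$, where $v$ satisfies the hypotheses of Lemma \ref{lem:V}(ii). Hence $v=V$, which contradicts $\omega(h_j)=\eta$.
\end{proof}

Let $\iota=0$ for type I and $\iota=1$ for type II. Let $x_h$ be the point with $\theta=0$, $V=h$, $y_1=\sqrt h$, and, for type II, $y_2=(h/4)^{1/\beta}$. Its other $y$-coordinates are zero.

\begin{prop}\label{prop:barrier}
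Let $0<\gamma<\beta$, $P(\gamma)>4$ and $\nu>0$. There is $\eta>0$ with the following property. Let $u$ be a strictly convex solution of $\det\nabla^2u=f_\tau$ in $\Sigma_2$, with the symmetries of type I or II, $u(0)=0$, and $D>0$ in $\mathcal C$. Suppose that
\[
0<\tau\le\eta,\qquad|u-U|\le\eta,\qquad|\nabla_y^2u-\mathrm{Id}|\le\eta\quad\mbox{in }\Sigma_2\setminus\{0\}.
\]
Then, for all small $h$, we have $u\le Ch$ in $\Sigma_h$ and
\be\label{eq:two}
c\,h^{(1+\nu)\left(\frac12+\frac{\gamma+\iota}\beta\right)}\le D(x_h)\le Ch.
\ee
\end{prop}

\begin{proof}
We treat type II and write $s=y_2$, $y'=(y_1,y_3,\dots,y_{n-2})$. For type I, take $y'=y$ and $s=0$, and omit the factors $s$ and the terms they produce.

\emph{Step 1}: The solution stays close to $U$ along the $s$-axis.

Let $p_s$ be the point of the axis with coordinate $s$, and let $\ell_s$ be the supporting plane there. By symmetry $\ell_s$ does not depend on $z$ or $y_1$. Put
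\[
u_{s,h}(z,y)=h^{-1}(u-\ell_s)\big(p_s+(h^{1/\beta}z,h^{1/2}y)\big),\qquad0\le s\le\tfrac12,\quad s^\beta\le h\le\tfrac12.
\]
In this range the density of $u_{s,h}$ converges to $|z|^\al$ as $\tau\to0$, uniformly in $s$ and $h$. We claim that for any $\eta_2\in(0,\eta_0)$, if $\eta$ is small enough, then
\be\label{eq:close}
\sup_{\Sigma_1}|u_{s,h}-U|\le\eta_2.
\ee
Otherwise take $\eta\to0$, points $s_j$, and the largest $h_j$ for which equality holds. Then $h_j\to0$, and a subsequence of $u_{s_j,h_j}$ converges to an entire solution whose Hessian in $y$ is the identity. The limit therefore equals $v(z)+y\cdot\phi(z)+|y|^2/2$. It is convex in $z$ for all $y$, so $\phi$ is affine. It is even in $z$ and has zero gradient at $0$, so $\phi=0$. Lemma \ref{lem:V}(ii) gives $v=V$, a contradiction.

The two upper bounds in the proposition follow from \eqref{eq:close}.

\emph{Step 2}: A subsolution.

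For small constants $a,h_0>0$, let
\[
W=a|y'|^2+s^\beta,\qquad G=\mathcal C\cap\{W<V<h_0\}.
\]
Let $\zeta>0$ be the eigenfunction in Lemma \ref{lem:V}(i), with maximum $1$, and set
\[
\Phi_0=y_1s\,H^\gamma\zeta,\qquad\chi=1-W/V,\qquad\Phi=\Phi_0\chi.
\]
Since $L_U=L_V+\Delta_y$, \eqref{eq:sep} gives
\[
L_U\Phi=\frac{\Phi_0}{\beta V}\Big[P(\gamma)-\Lambda+\big(\Lambda-P(\gamma-\beta)\big)\frac WV-\beta\,\frac{\Delta_y(y_1sW)}{y_1s}\Big].
\]
We have $2<\gamma<\beta$, so $P(\gamma-\beta)<0$. The last term in the brackets is $O(a+s^{\beta-2})$. Fix $a\le1/4$ and then $h_0\ll a$ so that $L_U\Phi\ge c\Phi_0/V$ in $G$.

Measure norms with the metric $\nabla^2U$. The product rule gives
\[
\frac{|\nabla^2\Phi|}\Phi\le C\Big(\frac1{V\zeta^2}+\frac1{V\chi^2}+\frac1{y_1^2}+\frac1{s^2}\Big)\le C\Big(\frac1V+|\nabla\log\Phi|^2\Big).
\]
To check the second inequality, use the orthogonal coordinates $(\theta,H,y)$. The $\theta$-component of $\nabla\log\Phi$ controls $V^{-1/2}\zeta^{-1}$, up to $CV^{-1/2}$, because $\zeta$ has simple zeros. The $H$-component is comparable to $V^{-1/2}(\gamma+\beta(1-\chi)/\chi)$ and controls $V^{-1/2}\chi^{-1}$. The $y_1$- and $s$-components are $1/y_1$ and $1/s$, up to errors $O(V^{-1/2}\chi^{-1})$. Thus \eqref{eq:obs} holds with $m=\Phi_0/V$.

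The difference $D$ solves $a^{ij}D_{ij}=0$, where
\[
(a^{ij})=\frac1{\det\nabla^2U}\int_0^1\operatorname{cof}\nabla^2\big(tu(x)+(1-t)u(\bar x)\big)\,dt .
\]
Let $x\in G$, and apply \eqref{eq:close} at the height $(2+1/a)V(z)$. In the rescaled variables, $x$ and $\bar x$ lie in a fixed compact subset of $\Sigma_1\setminus\{z=0\}$. By the interior estimates, $(a^{ij})$ is as close as we wish to $(\nabla^2U)^{-1}$, in the sense required after \eqref{eq:obs}, once $\eta_2$ and $\eta$ are small. Hence $a^{ij}(\Phi^{1+\nu})_{ij}\ge0$ in $G$.

\emph{Step 3}: Comparison.

The function $\Phi$ vanishes on $\pa G$ except on the part where $V=h_0$. On that compact set $z\neq0$ and $D$ is analytic. By oddness, $D=b\tilde D$ with $\tilde D$ analytic. We show that $\tilde D>0$ there; only points on the walls need to be checked.

At such a point, let $\Pi$ be the product of the linear functions defining the walls through it. Let $\Pi'$ be the lowest order nonzero Taylor polynomial of $D$. The operator $a^{ij}\pa_{ij}$, frozen at the point, is invariant under reflection in these mutually orthogonal walls. So it annihilates $\Pi$, as well as $\Pi'$. The product $\Pi\Pi'$ has one sign, and harmonic polynomials of different degrees are orthogonal. Hence $\Pi'$ has the same degree as $\Pi$ and, being divisible by $\Pi$, is a nonzero multiple of it. Thus $\tilde D>0$.

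It follows that $D\ge c\Phi^{1+\nu}$ on $\pa G$, and then in $G$ by the maximum principle. Evaluating at $x_h$ gives the lower bound in \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of the remaining assertions of Theorems \ref{thm:main} and \ref{thm:high}]
In each case we choose $\gamma$ and $\nu$, take $\eta$ from Proposition \ref{prop:barrier}, and apply Lemma \ref{lem:even} with $\eta/4$. If a solution covered by that lemma is $C^2$ at the origin, then $\omega\le\eta/4$ implies $|\nabla_y^2u(0)-\mathrm{Id}|\le\eta/4$. So for all small $h$,
\be\label{eq:half}
|u_h-U|\le\eta/2,\qquad|\nabla_y^2u_h-\mathrm{Id}|\le\eta/2\quad\mbox{in }\Sigma_2.
\ee

\medskip

Case 1: $n\ge4$ and $\al>\al^*$.

By \eqref{eq:crit}, we can choose $\gamma$ and $\nu$ with $P(\gamma)>4$ and $(1+\nu)(\frac12+\frac{\gamma+1}\beta)<1$. Let $u=u^{\va,\tau}$ be of type II, with $\va,\tau>0$ small. It is locally $C^{1,1}$ by Section \ref{sec:reg}. If it were $C^2$, then by \eqref{eq:half} some $u_h$ would satisfy the hypotheses of Proposition \ref{prop:barrier}. But \eqref{eq:two} is impossible for this choice of exponents. So $u\notin C^2$.

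\medskip

Case 2: $n\ge3$ and $\al>\al_*$.

Choose $\gamma$ and $\nu$ with $P(\gamma)>4$ and $(1+\nu)(\frac12+\frac\gamma\beta)<1$. Fix a small $\tau$, and consider the solutions $u^{\va,\tau}$ of type I. After the dilation in $y$, their restrictions to the sections $\{u^{\va,\tau}<1\}$ give members of one class $\mathcal S_K$ for all small $\va$.

Suppose that their Hessians have a common modulus of continuity near the origin. Then $u^{\va,\tau}\to u^{0,\tau}$ in $C^2$ near the origin as $\va\to0$. Lemma \ref{lem:even} applies to $u^{0,\tau}$, so we can fix $h$ such that $(u^{0,\tau})_h$ satisfies \eqref{eq:half}. For small $\va>0$, the function $(u^{\va,\tau})_h$ then satisfies the hypotheses of Proposition \ref{prop:barrier}. Again \eqref{eq:two} is impossible.

\medskip

Case 3: $n\ge3$ and $\al=\al_*$.

Suppose that the estimate holds for some $\delta\in(0,1)$. Since $P(\beta/2)=4$, we can choose $\gamma\in(\beta/2,\beta)$ and $\nu$ with
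\[
(1+\nu)\Big(\frac12+\frac\gamma\beta\Big)<1+\frac\delta{2\beta}.
\]
As in Case 2, we obtain a solution $u$ of type I which satisfies the hypotheses of Proposition \ref{prop:barrier} and is $C^{2,\delta}$ near the origin.

Let $z$ be the first component of $x_h$, let $e_1$ be the unit vector in the $y_1$-direction, and put $\psi(t)=u(z,te_1)-u(0,te_1)$. Since $u$ is convex and even in $z$, we have $\psi\ge0$. Moreover $\psi(0)\le Ch$ and $|\psi''|\le Ch^{\delta/\beta}$. Evaluating at $t=\pm h^{1/2-\delta/(2\beta)}$ gives $|\psi'(0)|\le Ch^{1/2+\delta/(2\beta)}$. Hence
\[
D(x_h)=\psi(\sqrt h)-\psi(-\sqrt h)\le Ch^{1+\delta/(2\beta)},
\]
which contradicts \eqref{eq:two} as $h\to0$.
\end{proof}

\end{document}
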